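\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\epsilon}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sd}{\mathsf{s}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\X}{\mathscr{X}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Instability of small fully localized solitary waves on deep water}
\author{Claude}
\date{Autonomous unpublished manuscript}

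\begin{document}
\maketitle

\begin{abstract}
We study fully localized gravity--capillary solitary waves on three-dimensional water of infinite depth, with speed $c=\sqrt{2(1-\ep^2)}$ slightly below the minimal phase speed. At leading order, their envelope is the groundstate of the cubic Schr\"odinger equation in the plane. That equation is mass-critical, so it does not determine their stability. We obtain the next term of the asymptotics and show that the momentum increases with the speed. We then prove that every small amplitude solitary wave of subcritical speed and nearly minimal energy, symmetric or not, is linearly unstable, with a positive eigenvalue asymptotic to an explicit multiple of $\ep^{5/2}$. These waves are also orbitally unstable as solutions of the full water wave equations.
\end{abstract}

\section{Introduction}

In the presence of surface tension, a three-dimensional fluid carries solitary waves which decay in all horizontal directions, often called lumps. For finite depth and strong surface tension, they were constructed in \cite{GS}, and the conditional stability of a set of such waves was proved in \cite{BGSW}. For weak surface tension and for infinite depth, lumps are oscillating wave packets. They were computed in \cite{KA,PVC} and observed in \cite{DCDA}. Their existence was proved by Buffoni, Groves, and Wahl\'en, in \cite{BGW18} for finite depth and in \cite{BGW22} for infinite depth. Model equations \cite{AC,AM} and numerical simulations \cite{WM} predict that lumps of this second kind are unstable when their amplitude is small. Instability is known for line solitary waves under transverse perturbations \cite{RT}, but, to our knowledge, neither stability nor instability has been proved for any lump on deep water. The purpose of this article is to prove the predicted instability.

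We choose units in which the gravity, the density, and the coefficient of surface tension are equal to one. The fluid occupies the region $z<\eta(t,\bx)$, $\bx=(x,y)\in\R^2$, and $\psi$ is the trace of the velocity potential on the surface. The equations are \cite{Za,CS}
\begin{equation}\label{ww}
\partial_t\eta=G(\eta)\psi,\qquad
\partial_t\psi=-\eta+\operatorname{div}\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}
-\frac{|\nabla\psi|^2}{2}
+\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)},
\end{equation}
where $G(\eta)$ is the Dirichlet--Neumann operator. The phase speed of linear waves attains its minimum $\sqrt2$ at wavenumber one. The lumps of \cite{BGW22} have speed $c=\sqrt{2(1-\ep^2)}$ and the form $\eta\approx\pm\ep Q(\ep\bx)\cos x$, where $Q$ is the groundstate of a cubic nonlinear Schr\"odinger equation (NLS) in the plane.

This NLS is mass-critical. Its linearization at $Q$ has no unstable eigenvalues, and it has a Jordan block of size four at the origin \cite{W85}. The quantity $dP/dc$, with $P$ the momentum, whose sign enters the Vakhitov--Kolokolov criterion \cite{VK,GSS}, vanishes at leading order. Stability is therefore decided by terms which the NLS omits.

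Boussa\"id and Comech \cite{BC} resolved the same degeneracy for the nonlinear Dirac equation in the nonrelativistic limit, and we follow their idea. One writes the solitary wave as the rescaled NLS groundstate plus a correction. The contribution of the correction to the conserved quantity is then found by pairing its equation with the scaling mode of the groundstate, so the correction itself need not be computed. In \cite{BC} the relevant term has relative size $\ep^2$ and the sign which corresponds to stability. For deep water it has relative size $\ep$ and the opposite sign. It comes from the mean flow induced by the packet, known from the formal envelope equations of Dysthe \cite{Dy} and Hogan \cite{Ho}. All other terms of that order drop out by parity.

The sign of $dP/dc$ does not by itself give instability. Shifting the envelope relative to the crests is a symmetry of the NLS but not of \eqref{ww}. It produces a small eigenvalue of the Hessian whose sign we do not know, so the spectral hypotheses of \cite{GSS} are not available. Instead, we follow the splitting of the Jordan block directly, as is done for the NLS in \cite{CP,CGNT}. The separation of frequencies and the use of the $L^1$-norm of the Fourier transform to measure the amplitude are taken from \cite{BGW18,BGW22}. The passage to nonlinear instability is a two-norm argument in the spirit of \cite{FSV}.

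\medskip

The article is organized as follows. Section~\ref{s-results} states the asymptotics of the waves (Theorem~\ref{t1}) and their instability (Theorem~\ref{t2}). The first theorem is proved in Section~\ref{s-waves} (convergence to the groundstate) and Section~\ref{s-vk} (energy and momentum). The second is proved in Sections~\ref{s-lin} and~\ref{s-nonlin}. Appendix~\ref{s-app} contains the expansion of the Dirichlet--Neumann operator.

\subsection*{Notations}

We write $u(\bx)=\int\hat u(k)e^{ik\cdot\bx}\,dk$, $k=(k_1,k_2)$, $D=-i\nabla$, and $\la k\ra=(1+|k|^2)^{1/2}$. Spaces of complex functions are treated as real spaces, with $\la u,v\ra=\Re\int u\bar v$ and $\|u\|=\|u\|_{L^2}$. We set
\[
\|u\|_{W^r}=\int\la k\ra^r|\hat u(k)|\,dk,\qquad
M=\frac{D_1^2}{|D|},\qquad \sd=|D|^{-1/2}.
\]
In the plane, $\|u\|_{W^0}^2\le C\|u\|\,\|\Delta u\|$. The energy space is $\X=H^1\times\dot H^{1/2}$, and $\X^s=\la D\ra^{-s}\X$.

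An $n$-linear operator $T$ has symbol $a$ if
\[
\widehat{T(u_1,\dots,u_n)}(k)=\int_{k^1+\dots+k^n=k}a(k^1,\dots,k^n)\prod_{j}\hat u_j(k^j).
\]
Symbols of translation invariant $n$-linear forms are defined in the same way, with $k=0$. If $|a|\le1$, Young's inequality gives, for $v=T(u_1,\dots,u_n)$,
\begin{equation}\label{young}
\|v\|_{W^0}\le\prod_{j\ge1}\|u_j\|_{W^0},\qquad
\|v\|\le\|u_1\|\prod_{j\ge2}\|u_j\|_{W^0},\qquad
\|\hat v\|_{L^\infty}\le\|u_1\|\|u_2\|\prod_{j\ge3}\|u_j\|_{W^0}.
\end{equation}
Except in Section~\ref{s-nonlin}, constants do not depend on $\ep$ or on the solitary wave.

\section{Main results}\label{s-results}

The energy and the momentum are
\[
H=\frac12\la G(\eta)\psi,\psi\ra+U(\eta),\qquad
U(\eta)=\int\Big(\frac{\eta^2}{2}+\sqrt{1+|\nabla\eta|^2}-1\Big),\qquad
P=-\la\eta_x,\psi\ra.
\]
In the frame moving with speed $c$ along the $x$-axis, \eqref{ww} takes the form $\partial_tu=\cJ(H-cP)'(u)$, where $u=(\eta,\psi)$ and $\cJ(a,b)=(b,-a)$. Completing the square gives
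\begin{equation}\label{square}
H-cP=\frac12\big\la G(\eta)(\psi-\Psi(\eta)),\psi-\Psi(\eta)\big\ra+S_c(\eta),
\end{equation}
where
\[
\Psi(\eta)=-cG(\eta)^{-1}\eta_x,\qquad
S_c=U-c^2L,\qquad L(\eta)=\frac12\la G(\eta)^{-1}\eta_x,\eta_x\ra.
\]
A \emph{solitary wave} is a pair $u_c=(\eta,\Psi(\eta))$ with $0\ne\eta\in H^1\cap W^1$ and $S_c'(\eta)=0$. It satisfies
\begin{equation}\label{HP}
P=2cL(\eta),\qquad H=U(\eta)+c^2L(\eta)=S_c(\eta)+cP.
\end{equation}
The linearization at $u_c$ is $\cJ\cL$, where $\cL:\X\to\X^*$ is the Hessian of $H-cP$. Its domain is $\{w\in\X:\cJ\cL w\in\X\}$.

Let $Q(X,Y)$ be the positive solution of
\begin{equation}\label{nls}
-\tfrac12Q_{XX}-Q_{YY}+Q=\tfrac{11}{16}Q^3
\end{equation}
which decays at infinity and depends only on $\varrho=2X^2+Y^2$. It is unique \cite{Kw} and belongs to the Schwartz class. We define two positive constants,
\[
\fm=\la MQ^2,Q^2\ra,\qquad \fv=\int\varrho\,Q^2.
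\]
We consider solitary waves such that
\begin{equation}\label{class}
0<c<\sqrt2,\qquad \|\eta\|_{W^1}\le\delta_0,\qquad H\le\|Q\|^2+\delta_0,
\end{equation}
and we define $\ep>0$ by $c^2=2(1-\ep^2)$.

\begin{theorem}\label{t1}
If $\delta_0>0$ is sufficiently small, the following holds.
\begin{enumerate}
\item Every solitary wave satisfying \eqref{class} has $\eta,\psi\in H^\infty$ and $\ep\le C\delta_0$. After a translation, there is $\vartheta\in\R$ such that
\[
\|\eta-\ep Q(\ep\bx)\cos(x+\vartheta)\|_{W^1}\le C\ep^2.
\]
\item Its energy and momentum satisfy
\[
H=\|Q\|^2-\tfrac34\fm\ep+O(\ep^2),\qquad
\sqrt2\,P=\|Q\|^2-\tfrac34\fm\ep+O(\ep^2).
\]
\item For all small $\ep>0$ there are two such waves with $\eta$ even in $x$ and in $y$, with $\vartheta=0$ and $\vartheta=\pi$. They form two $C^1$ branches, on each of which
\[
\frac{dP}{dc}=\frac{3\fm}{8\ep}+O(1)>0.
\]
\end{enumerate}
\end{theorem}

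\begin{remark}
The existence of the two even waves is the result of \cite{BGW22}; we reprove it in passing. By part~2, any sequence of solitary waves with $0<c<\sqrt2$ and $\|\eta\|_{W^1}\to0$ has $\liminf H\ge\|Q\|^2$. The last condition in \eqref{class} thus says that the energy is nearly minimal among small waves.
\end{remark}

\begin{theorem}\label{t2}
If $\delta_0>0$ is sufficiently small, every solitary wave $u_c$ satisfying \eqref{class} has the following properties.
\begin{enumerate}
\item The operator $\cJ\cL$ has a positive eigenvalue
\[
\lambda=\Big(\frac{3\fm}{2\fv}\Big)^{1/2}\ep^{5/2}+O(\ep^3),
\]
with an eigenvector in $H^\infty\times H^\infty$.
\item For every $R>0$ there are $\delta>0$, times $T_n>0$, and initial data $u_n(0)\to u_c$ in $H^\infty\times H^\infty$ with the following property. If $u_n\in C([0,T_n],\X^8)$ solves \eqref{ww} with these data and $\sup_t\|u_n(t)\|_{\X^8}\le R$, then
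\[
\inf_{a\in\R^2}\|u_n(T_n)-u_c(\cdot-a)\|_{\X}\ge\delta.
\]
In particular, $u_c$ is orbitally unstable in $H^{s+1}\times H^{s+1/2}$ for every $s\ge8$.
\end{enumerate}
\end{theorem}

\begin{remark}
Orbital stability means that all data close enough to $u_c$ give global solutions which remain in a prescribed neighborhood of the set of translates of $u_c$. The Cauchy problem is locally well-posed in the above spaces \cite{ABZ}.
\end{remark}

\begin{remark}
We do not claim that $\lambda$ is the only unstable eigenvalue. We also do not treat finite depth, where the mean flow enters the envelope equation already at leading order, or waves of large amplitude, some of which appear to be stable \cite{WM}.
\end{remark}

\section{Solitary waves in the small amplitude limit}\label{s-waves}

\subsection{Reduction to frequencies near the carrier}

By Lemma~\ref{l-dn}, for $\eta$ small in $W^1$,
\begin{equation}\label{series}
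S_c(\eta)=\frac12\la g_c(D)\eta,\eta\ra+\sum_{n\ge3}S_{c,n}(\eta),
\end{equation}
where $S_{c,n}$ is an $n$-linear form with symbol bounded by $C^n\prod_j|k^j|^{1/2}\la k^j\ra^{1/2}$, and
\begin{equation}\label{g}
g_c(k)=1+|k|^2-c^2\frac{k_1^2}{|k|}=(|k|-1)^2+\frac{2k_2^2}{|k|}+(2-c^2)\frac{k_1^2}{|k|}.
\end{equation}
We write $S_c'(\eta)=g_c(D)\eta+\mathcal F(\eta)$. Let $\mathbf e=(1,0)$, and let $\Omega$ be the union of the two discs $|k\mp\mathbf e|<1/10$. Put $\Pi=1_\Omega(D)$ and $\Pi'=1-\Pi$. For $0\le c\le\sqrt2$ one has $g_c(k)\ge\la k\ra^2/C$ outside $\Omega$.

\begin{lemma}\label{l-red}
There is $r_0>0$ such that, for $0\le c\le\sqrt2$ and $\eta_1\in\Pi L^2$ with $\|\eta_1\|_{W^1}\le r_0$, the equation $\Pi'S_c'(\eta_1+\eta_2)=0$ has a unique solution $\eta_2=\Theta(\eta_1)\in\Pi'W^1$ with $\|\eta_2\|_{W^1}\le r_0$. One has $\Theta=\sum_{n\ge2}\Theta_n$, where $\Theta_n$ is $n$-linear with symbol bounded by $C^n|k|^{1/2}\la k\ra^{-3/2}$. With $\eta=\eta_1+\Theta(\eta_1)$,
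\begin{gather}
\cR(\eta_1):=\Pi\mathcal F(\eta)=\cR_3(\eta_1)+\sum_{n\ge5}\cR_n(\eta_1),\label{R}\\
\Upsilon(\eta_1):=|D|^{1/2}\Psi(\eta)=-c\,\sd\,\partial_x\eta_1+\sum_{n\ge2}\Upsilon_n(\eta_1),\qquad \Pi\Upsilon_2=0,\label{Ups}\\
L(\eta)=\frac12\la M\eta_1,\eta_1\ra+\sum_{n\ge4}\tilde L_n(\eta_1),\qquad
S_c(\eta)=\frac12\la g_c(D)\eta_1,\eta_1\ra+\sum_{n\ge4}\tilde S_n(\eta_1).\label{LS}
\end{gather}
The symbols of the $n$-linear terms in \eqref{R}--\eqref{LS}, and their derivatives in $c$, are bounded by $C^n$.
\end{lemma}

\begin{proof}
The equation is $\eta_2=-g_c(D)^{-1}\Pi'\mathcal F(\eta_1+\eta_2)$. The $n$-linear term of the right-hand side, $n\geq 2$, has symbol bounded by
\[
C^n|k|^{1/2}\la k\ra^{-3/2}\prod_j|k^j|^{1/2}\la k^j\ra^{1/2}.
\]
By \eqref{young}, the right-hand side is a contraction on a small ball in $W^1$. When an output of frequency $k$ is substituted as an input, the two weights combine to $|k|/\la k\ra\le1$. Hence the symbol of $\Theta_n$, divided by $|k|^{1/2}\la k\ra^{-3/2}$, is bounded by the $n$th Taylor coefficient of the solution $v(u)$ of the scalar equation $v=\sum_{j\ge2}C^j(2u+v)^j$, $v(0)=0$. This solution is analytic at zero, which gives the bound on $\Theta_n$.

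Substitution into the series for $\mathcal F$, $\Psi$, $L$, and $S_c$ gives the other bounds. They also hold for $c$ in a complex neighborhood of $[0,\sqrt2]$, and hence for the derivatives in $c$. The missing terms in \eqref{R}--\eqref{LS} vanish because a sum of two or four points of $\Omega$ does not lie in $\Omega$.
\end{proof}

Small solitary waves thus correspond to solutions of
\begin{equation}\label{reduced}
g_c(D)\eta_1+\cR(\eta_1)=0.
\end{equation}
The left-hand side is the gradient of $S_c(\eta_1+\Theta(\eta_1))$. In particular, $\cR_3$ is the gradient of
\begin{equation}\label{S4}
\tilde S_4(\eta_1)=-\frac18\int|\nabla\eta_1|^4-c^2L_4(\eta_1)-\frac{c^4}{2}\big\la g_c(D)^{-1}L_3'(\eta_1),L_3'(\eta_1)\big\ra,
\end{equation}
where $L_3$ and $L_4$ are the cubic and quartic parts of $L$.

Let $\tau_a$ denote translation by $a\in\R^2$. Since $\hat\eta_1$ has compact support, $a\mapsto\tau_a\eta_1$ is smooth with values in $\Pi L^2$. The maps $\Theta$ and $\Upsilon$ commute with translations. Hence $a\mapsto\tau_a\eta$ is smooth with values in $H^1\cap W^1$, and $\eta,\,|D|^{1/2}\psi\in H^\infty$. By \eqref{Ups} and the last inequality in \eqref{young}, the Fourier transform of $|D|^{1/2}\psi$ is bounded near zero. Since $|k|^{-1}$ is locally integrable, $\psi\in H^\infty$.

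\subsection{The envelope equation}

Fix $\vartheta\in\R$; all estimates will be uniform in $\vartheta$. Let $\xi$ be the frequency dual to $(X,Y)=\ep\bx$, and let $\Pi^\ep$ be the projection onto the frequencies $|\xi|<1/(10\ep)$. The map
\[
E:\Pi^\ep L^2(\R^2,\mathbb C)\to\Pi L^2(\R^2,\R),\qquad
E\zeta=\ep\Re\big(\zeta(\ep\bx)e^{i(x+\vartheta)}\big),
\]
is a bijection. It satisfies $\la E\zeta,E\zeta'\ra=\frac12\la\zeta,\zeta'\ra$ and $\|E\zeta\|_{W^0}=\ep\|\zeta\|_{W^0}$.

Set $p_0(\xi)=1+\frac12\xi_1^2+\xi_2^2$. Define $p^\ep(\xi)=g_c(\mathbf e+\ep\xi)/(2\ep^2)$ for $|\xi|<1/(10\ep)$, and $p^\ep=p_0$ elsewhere. By \eqref{g} and Taylor's formula, there is an odd real polynomial $p_1$ of degree three such that
\begin{equation}\label{p}
p^\ep\asymp\la\xi\ra^2,\qquad |p^\ep-p_0|\le C\ep\la\xi\ra^3,\qquad
|p^\ep-p_0-\ep p_1|\le C\ep^2\la\xi\ra^4.
\end{equation}
With $\eta_1=E\zeta$, equation \eqref{reduced} is equivalent to
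\begin{equation}\label{env}
\Phi^\ep(\zeta):=p^\ep(D)\zeta-F^\ep(\zeta)=0,\qquad
F^\ep(\zeta)=-\frac1{2\ep^2}E^{-1}\cR(E\Pi^\ep\zeta).
\end{equation}
Indeed, any solution of \eqref{env} satisfies $\zeta=\Pi^\ep\zeta$.

\begin{lemma}\label{l-env}
There is a real quartic form $q$, invariant under translations and phase rotations and with symbol linear in the frequencies, with the following property. Let
\begin{align*}
I_0(\zeta)&=\frac12\la p_0(D)\zeta,\zeta\ra-\frac{11}{64}\int|\zeta|^4,\\
I_1(\zeta)&=-\frac14\la M|\zeta|^2,|\zeta|^2\ra+\frac12\la p_1(D)\zeta,\zeta\ra+q(\zeta),
\end{align*}
and write $I_j'(\zeta)=p_j(D)\zeta-F_j(\zeta)$. Then, for each ball $\mathbb B\subset H^2$,
\begin{equation}\label{F}
F^\ep=F_0+\ep F_1+O(\ep^2)\quad\text{in }C^2(\mathbb B,L^2).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{young}, the term of $F^\ep$ coming from $\cR_n$ has norm at most $C^n\ep^{n-3}$ as an $n$-linear map from $H^2$ to $L^2$. So the terms with $n\ge5$ contribute $O(\ep^2)$, and it remains to expand \eqref{S4}.

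For $\eta_1=\Re(a(\bx)e^{i(x+\vartheta)})$, the restriction on frequencies gives
\[
\tilde S_4(\eta_1)=(2\pi)^2\int_{\kappa^1+\kappa^2=\kappa^3+\kappa^4}
\gamma(\kappa)\,\hat a(\kappa^1)\hat a(\kappa^2)\overline{\hat a(\kappa^3)\hat a(\kappa^4)},
\]
where $\kappa=(\kappa^1,\dots,\kappa^4)$ and $|\kappa^j|<1/10$. The symbol $\gamma=1$ would give $\int|a|^4$. We use the formulas of Lemma~\ref{l-L}, with $\varphi=|D|^{-1}\partial_x\eta_1$ and $r=\operatorname{div}(\eta_1\nabla\varphi)$. Each of the quadratic expressions $r$ and $L_3'(\eta_1)$ has a low part, with frequencies near zero, and a part with frequencies near $\pm2\mathbf e$.

The low part of $L_3'(\eta_1)$ has symbol $O(|\kappa|)$. Indeed, in \eqref{L3} the low part of $\eta_x^2-|\nabla\varphi|^2$ has a smooth symbol which vanishes at $\kappa=0$, and the other two terms carry a multiplier of size $O(|k|)$. Its contribution to $\gamma$ is therefore $O(|\kappa|^2)$.

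The map $\eta_1\mapsto\nabla\varphi$ has the even symbol $-k_1k/|k|$, equal to $-\mathbf e$ at $k=\pm\mathbf e$. So the low part of $r$, as a bilinear expression in $a$ and $\bar a$, has symbol $-\frac i2(\kappa^1-\kappa^3)\cdot(\mathbf e+O(|\kappa|))$. Through the term $-\frac{c^2}{2}\la|D|^{-1}r,r\ra$ it contributes
\[
-\frac{c^2}{8}\frac{(\kappa^1_1-\kappa^3_1)^2}{|\kappa^1-\kappa^3|}+O(|\kappa|^2).
\]

All remaining contributions to $\gamma$ are smooth in $(\kappa,c)$. Their value at $\kappa=0$, $c^2=2$ is obtained by substituting $\eta_1=\cos x$ and replacing integrals by averages. Then $\varphi=-\sin x$, $r=\sin2x$, $L_3'=-\frac12\cos2x$, $L_4=\frac18-\frac3{16}$, and $g_c(2\mathbf e)=1$. So this value is $-\frac3{64}+\frac18-\frac14=-\frac{11}{64}$. Altogether, for some linear function $l$,
\[
\gamma(\kappa)=-\frac{11}{64}+l(\kappa)-\frac14\frac{(\kappa^1_1-\kappa^3_1)^2}{|\kappa^1-\kappa^3|}+O(|\kappa|^2+\ep^2).
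\]
This remains true if $\gamma$ is extended by zero to the set where some $|\kappa^j|\ge1/10$.

The cubic part of $-F^\ep$ is the gradient of $\ep^{-2}\tilde S_4(E\Pi^\ep\zeta)$, which is the quartic form with symbol $\gamma(\ep\xi^1,\dots,\ep\xi^4)$. The remainder in the gradient has symbol $O(\ep^2\sum_j\la\xi^j\ra^2)$, the sum being over its three inputs. By \eqref{young}, it is $O(\ep^2)$ as a trilinear map from $H^2$ to $L^2$.
\end{proof}

The symbols $p_1$ and $l$ are odd. Hence
\begin{equation}\label{even}
I_1(\zeta)=-\tfrac14\la M|\zeta|^2,|\zeta|^2\ra\qquad\text{if }\zeta(-X,-Y)=\zeta(X,Y).
\end{equation}

\subsection{Convergence to the groundstate}

We use two known facts about \eqref{nls}. The first is the sharp inequality \cite{W83,Kw}
\begin{equation}\label{GN}
\frac{11}{32}\|\zeta\|_{L^4}^4\le\frac{\|\zeta\|^2}{\|Q\|^2}\Big(\frac12\|\zeta_X\|^2+\|\zeta_Y\|^2\Big),
\end{equation}
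in which equality holds only for multiples of translates and dilates of $Q$. The second is nondegeneracy \cite{W85,Kw,CGNT}. The Hessian $\sA_0=I_0''(Q)$ acts on real and imaginary parts by
\[
\ell_+=p_0(D)-\tfrac{33}{16}Q^2,\qquad \ell_-=p_0(D)-\tfrac{11}{16}Q^2.
\]
It is self-adjoint and Fredholm, and its kernel $\cK$ is spanned by
\[
n_0=iQ,\qquad n_1=Q_X,\qquad n_2=Q_Y.
\]
We denote by $\pi_{\cK}$ the orthogonal projection onto $\cK$.

\begin{lemma}\label{l-compact}
Consider a sequence of solitary waves with $0<c_n<\sqrt2$, $\|\eta^{(n)}\|_{W^1}\to0$, and $\limsup H\le\|Q\|^2$. Then $\ep_n\le C\|\eta^{(n)}\|_{W^1}$. After translations and a choice of $\vartheta_n$, a subsequence of the envelopes $\zeta_n=E^{-1}\Pi\eta^{(n)}$ converges to $Q$ in $H^2$.
\end{lemma}

\begin{proof}
Let $a_n=\|\Pi\eta^{(n)}\|_{W^0}$; it is positive by Lemma~\ref{l-red}. By \eqref{g} and \eqref{reduced}, $\ep_n^2a_n\le Ca_n^3$, so $\ep_n\le C_1a_n$.

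We first define the envelope $\zeta_n$ using the scale $\ep_n'=C_1a_n$ in place of $\ep_n$. Put $\omega_n=(\ep_n/\ep_n')^2\le1$, and assume that $\omega_n\to\omega$. The estimate \eqref{F} holds for this scale, since its proof only used $|c^2-2|\le2\ep^2$. The linear symbol is comparable to $\omega_n+|\xi|^2$ on the support of $\hat\zeta_n$, and it converges locally uniformly to $p_0+\omega-1$.

Now $\|\zeta_n\|_{W^0}=1/C_1$, and $\|\zeta_n\|$ is bounded because the energy is. By \eqref{young}, the nonlinear term in \eqref{env} is bounded in $L^2$, so $\zeta_n$ is bounded in $H^2$. Then \eqref{F} gives
\[
C_1^{-2}\le C\|\zeta_n\|\,\|\Delta\zeta_n\|\le C\|\zeta_n\|_{L^\infty}^2+o(1).
\]
After translations, a subsequence converges weakly in $H^2$ to some $\zeta\ne0$, which solves $(p_0(D)+\omega-1)\zeta=\frac{11}{16}|\zeta|^2\zeta$. The Pohozaev identities for this equation read
\[
\omega\|\zeta\|^2=\tfrac{11}{32}\|\zeta\|_{L^4}^4=\tfrac12\|\zeta_X\|^2+\|\zeta_Y\|^2.
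\]
Thus $\omega>0$, and $\|\zeta\|\ge\|Q\|$ by \eqref{GN}.

On the other hand, $\|\Pi'\eta^{(n)}\|_{H^1}\to0$ by Lemma~\ref{l-red}, so \eqref{HP} gives
\begin{equation}\label{H0}
H=\tfrac12\big\la(1+|D|^2+c_n^2M)E\zeta_n,E\zeta_n\big\ra+o(1)=\|\zeta_n\|^2+o(1).
\end{equation}
Hence $\|\zeta\|=\|Q\|$, the convergence is strong in $L^2$, and equality holds in \eqref{GN}. It follows that $\zeta=\sqrt\omega\,Q(\sqrt\omega\,\cdot)$ up to a translation and a phase.

Since $\omega>0$, we can return to the scale $\ep_n$. For suitable translations and phases, the envelopes are bounded in $H^2$ and converge to $Q$ in $L^2$. Then $F^{\ep_n}(\zeta_n)\to F_0(Q)$ in $L^2$, and \eqref{p}, \eqref{env} give convergence in $H^2$.
\end{proof}

\begin{lemma}\label{l-inv}
If $\ep$, $\|\zeta-Q\|_{H^2}$, and $\|\mathsf B\|_{H^2\to L^2}$ are small, the map
\[
H^2\times\cK\to L^2\times\cK,\qquad
(w,a)\mapsto\big((\Phi^\ep)'(\zeta)w+\mathsf Bw+a,\ \pi_{\cK}w\big)
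\]
has a uniformly bounded inverse.
\end{lemma}

\begin{proof}
Apply $p^\ep(D)^{-1}$ to the first component. By \eqref{p}, $|1/p^\ep-1/p_0|\le C\ep$. Also, $F_0'(Q)$ is bounded on $H^2$. By \eqref{F}, the resulting operator on $H^2\times\cK$ is therefore close in norm to $(w,a)\mapsto(p_0(D)^{-1}(\sA_0w+a),\pi_{\cK}w)$, which is invertible.
\end{proof}

The functional $I_1$ is invariant under translations and phase rotations, so $I_1'(Q)\perp\cK$. Define $Q_1\in H^\infty$ by
\begin{equation}\label{Q1}
\sA_0Q_1=-I_1'(Q),\qquad Q_1\perp\cK.
\end{equation}
By \eqref{p} and \eqref{F}, $\|\Phi^\ep(Q+\ep Q_1)\|=O(\ep^2)$.

Consider a wave satisfying \eqref{class}. By Lemma~\ref{l-compact}, $\|\zeta-Q\|_{H^2}$ is as small as we wish if $\delta_0$ is small. Translations of $\eta$ and changes of $\vartheta$ produce all translations and phase rotations of $\zeta$. By the implicit function theorem, we can use them to arrange that $\zeta-Q\perp\cK$. Then $w=\zeta-Q-\ep Q_1$ satisfies $\pi_{\cK}w=0$ and
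\[
\|(\Phi^\ep)'(Q+\ep Q_1)w\|\le C(\ep^2+\|w\|_{H^2}^2).
\]
Lemma~\ref{l-inv} now gives
\begin{equation}\label{zeta}
\|\zeta-Q-\ep Q_1\|_{H^2}\le C\ep^2.
\end{equation}
In particular,
\begin{equation}\label{size}
\|\eta_1\|\le C,\qquad\|\eta_1\|_{W^1}\le C\ep,\qquad\|\Theta(\eta_1)\|_{W^1}\le C\ep^2.
\end{equation}
This proves Theorem~\ref{t1}~(1).

For $\vartheta\in\{0,\pi\}$, the function $\eta$ is even in $x$ and $y$ exactly when $\zeta(X,Y)=\overline{\zeta(-X,Y)}=\zeta(X,-Y)$. These conditions define a subspace which is preserved by $\Phi^\ep$ and is orthogonal to $\cK$. By the proof of Lemma~\ref{l-inv}, $(\Phi^\ep)'(\zeta)$ has a uniformly bounded inverse on this subspace for symmetric $\zeta$ near $Q$. Since $\|\Phi^\ep(Q)\|=O(\ep)$, the contraction principle gives a unique symmetric solution of \eqref{env} in a fixed small ball about $Q$, at distance $O(\ep)$ from $Q$. By \eqref{H0}, the corresponding wave satisfies \eqref{class} for small $\ep$. The implicit function theorem, applied to \eqref{reduced} on even functions, and this uniqueness show that $\eta_1$ is a $C^1$ function of $c$.

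\section{Vakhitov--Kolokolov condition for deep water lumps}\label{s-vk}

Let $\zeta$ be as in \eqref{zeta}, and put
\[
\sA=(\Phi^\ep)'(\zeta),\qquad \sA_1=I_1''(Q)+I_0'''(Q)[Q_1].
\]
Both operators are symmetric. By \eqref{p}, \eqref{F}, and \eqref{zeta},
\begin{equation}\label{A}
\|(\sA-\sA_0-\ep\sA_1)\phi\|\le C\ep^2\|\phi\|_{H^4}.
\end{equation}
Differentiating \eqref{Q1} along the symmetries gives
\begin{equation}\label{sym}
\sA_1n_0=-\sA_0(iQ_1),\qquad \sA_1n_1=-\sA_0\partial_XQ_1,\qquad \sA_1n_2=-\sA_0\partial_YQ_1.
\end{equation}

We will need the generalized kernel of the linearized NLS \cite{W85}. Let $Q_\omega=\sqrt\omega\,Q(\sqrt\omega\,\cdot)$ and
\[
\alpha_0=\partial_\omega Q_\omega|_{\omega=1}=\tfrac12(Q+XQ_X+YQ_Y),\quad
\beta_0=-\tfrac i8\varrho Q,\quad \beta_1=-iXQ,\quad\beta_2=-\tfrac i2YQ.
\]
Let $\alpha_2\in H^\infty$ be the even real solution of $\ell_+\alpha_2=\frac18\varrho Q$. Direct computation gives
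\begin{equation}\label{chain}
\sA_0\alpha_0=-Q,\qquad \sA_0\beta_0=i\alpha_0,\qquad\sA_0\alpha_2=i\beta_0,\qquad
\sA_0\beta_j=in_j\quad(j=1,2),
\end{equation}
and, after integration by parts,
\begin{equation}\label{pair}
\la Q,\alpha_0\ra=0,\qquad \la Q,\alpha_2\ra=-\tfrac18\la\alpha_0,\varrho Q\ra=\tfrac1{16}\fv.
\end{equation}
The first identity in \eqref{pair} expresses the criticality of the NLS. The next lemma gives the first correction to it.

\begin{lemma}\label{l-vk}
There is $\alpha_1\in H^\infty$ such that $\sA_0\alpha_1+\sA_1\alpha_0=-Q_1+iQ_X$. Moreover,
\[
\la Q,Q_1\ra=-\tfrac38\fm,\qquad \la Q,\alpha_1\ra+\la Q_1,\alpha_0\ra=-\tfrac3{16}\fm.
\]
\end{lemma}

\begin{proof}
The function $Q_\omega$ solves $I_0'(Q_\omega)+(\omega-1)Q_\omega=0$. Put $\sA_{0,\omega}=I_0''(Q_\omega)+\omega-1$, so that $\sA_{0,\omega}\partial_\omega Q_\omega=-Q_\omega$. Let $Q_{1,\omega}$ be the solution of
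\[
\sA_{0,\omega}Q_{1,\omega}=-I_1'(Q_\omega)
\]
orthogonal to $\ker\sA_{0,\omega}$. It depends smoothly on $\omega$ in every $H^s$, since the operator and its kernel do. Differentiation at $\omega=1$ gives $\sA_0\partial_\omega Q_{1,\omega}+\sA_1\alpha_0=-Q_1$. So we can take $\alpha_1=\partial_\omega Q_{1,\omega}|_{\omega=1}+\beta_1$.

By \eqref{even}, $I_1(Q_\omega)=-\frac14\fm\omega^{3/2}$. Pairing the equation for $Q_{1,\omega}$ with the scaling mode $\partial_\omega Q_\omega$, we obtain
\[
\la Q_\omega,Q_{1,\omega}\ra=\la\partial_\omega Q_\omega,I_1'(Q_\omega)\ra=\partial_\omega I_1(Q_\omega)=-\tfrac38\fm\,\omega^{1/2}.
\]
This identity and its derivative at $\omega=1$ give the two formulas, since $\la Q,\beta_1\ra=0$.
\end{proof}

Put $b=Q+\ep(Q_1-iQ_X)$ and $\alpha=\alpha_0+\ep\alpha_1$. By \eqref{A} and Lemma~\ref{l-vk},
\begin{equation}\label{b}
\|\sA\alpha+b\|=O(\ep^2),\qquad \la b,\alpha\ra=-\tfrac3{16}\fm\ep+O(\ep^2).
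\end{equation}

We can now finish the proof of Theorem~\ref{t1}. The symbol of $M$ at $\mathbf e+\ep\xi$ is $1+\ep\xi_1+O(\ep^2|\xi|^2)$, so $E^{-1}M\eta_1=b+O(\ep^2)$ in $L^2$. By \eqref{HP}, \eqref{LS}, and \eqref{size},
\[
P=\frac c2\la b,\zeta\ra+O(\ep^2)=\frac1{\sqrt2}\big(\|Q\|^2+2\ep\la Q,Q_1\ra\big)+O(\ep^2).
\]
Similarly, $S_c(\eta)=O(\ep^2)$, so $H=\sqrt2P+O(\ep^2)$. This proves part~2.

On an even branch, put $\dot\zeta=E^{-1}\partial_c\eta_1$. Differentiating \eqref{reduced} in $c$ and using Lemma~\ref{l-red}, we get $\ep^2\sA\dot\zeta=cb+O(\ep^2)$ in $L^2$. Since $\sA$ has a uniformly bounded inverse on the symmetric subspace, $\|\dot\zeta\|=O(\ep^{-2})$. By \eqref{LS}, the gradient of $L(\eta_1+\Theta(\eta_1))$ is $M\eta_1+O(\ep^2)$, and its partial derivative in $c$ is $O(\ep^2)$. Hence, by \eqref{b},
\[
\frac{dP}{dc}=c\la b,\dot\zeta\ra+O(1)=-c\la\alpha,\sA\dot\zeta\ra+O(1)
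=-\frac{c^2}{\ep^2}\la\alpha,b\ra+O(1)=\frac{3\fm}{8\ep}+O(1).
\]
This proves part~3.

\section{Linear instability}\label{s-lin}

\subsection{Reduction of the eigenvalue problem}

Fix a wave satisfying \eqref{class}. Write $G=G(\eta)$, $A=S_c''(\eta)$, $Z=\Psi'(\eta)$, and $\Gamma=|D|^{1/2}Z$. By Lemma~\ref{l-dn}, \eqref{young}, and \eqref{size},
\begin{equation}\label{ops}
\|A-g_c(D)\|_{H^1\to H^{-1}}\le C\ep,\qquad\|\Gamma\|_{H^1\to L^2}\le C,\qquad
G^{-1}=\sd\,\cN\sd,\quad\|\cN-1\|_{L^2\to L^2}\le C\ep.
\end{equation}
By \eqref{square}, for $w=(h,\chi)\in\X$,
\begin{equation}\label{hess}
\la\cL w,w\ra=\la Ah,h\ra+\la G(\chi-Zh),\chi-Zh\ra.
\end{equation}
The equation $\cJ\cL w=\lambda w$ therefore reads
\begin{equation}\label{eig}
\lambda h=G(\chi-Zh),\qquad \lambda\chi=-Ah+Z^*G(\chi-Zh).
\end{equation}
Let $V=H^1\cap\dot H^{-1/2}$; the Schwartz class is a dense subspace of $V$. For $\lambda\ne0$, the system \eqref{eig} holds if and only if $h\in V$, $\chi=Zh+\lambda G^{-1}h$, and $\fp_\lambda(h,h')=0$ for all $h'\in V$, where
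\[
\fp_\lambda(h,h')=\la Ah,h'\ra+\lambda\la\Gamma h,\sd h'\ra-\lambda\la\sd h,\Gamma h'\ra+\lambda^2\la\cN\sd h,\sd h'\ra.
\]

\begin{lemma}\label{l-pencil}
For $0<\mu\le1$ there are operators
\[
\sP(\mu)=\sA-i\mu+\mathsf R(\mu),\qquad\|\mathsf R(\mu)\|_{H^2\to L^2}\le C\ep^2\mu,
\]
continuous in $\mu$, such that $\lambda=\ep^2\mu/c$ is an eigenvalue of $\cJ\cL$ whenever $\sP(\mu)$ has a nontrivial kernel in $H^2$.
\end{lemma}

\begin{proof}
Let $T=1+\Theta'(\eta_1)$, acting on $\Pi L^2$. Differentiating the equations which define $\Theta$ and $\cR$ gives
\begin{equation}\label{T}
\Pi'AT=0,\qquad \Pi AT=g_c(D)+\cR'(\eta_1)=2\ep^2E\sA E^{-1}.
\end{equation}
Moreover, $\Gamma T=\Upsilon'(\eta_1)$. For $h\in\Pi L^2$, Lemma~\ref{l-red}, \eqref{young}, and \eqref{size} yield
\begin{gather}
\|(T-1)h\|_{H^1}+\|\sd(T-1)h\|+\|\Pi'\Gamma Th\|\le C\ep\|h\|,\label{e1}\\
\|\Pi\Gamma Th+c\,\sd h_x\|\le C\ep^2\|h\|,\qquad \|\sd\Gamma Th\|\le C\|h\|.\label{e2}
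\end{gather}
For the last estimate, we used that the Fourier transform of $\Gamma Th$ is bounded by $C\|h\|$ on $|k|<1/2$, by the last inequality in \eqref{young}.

Equip $\Pi'V$ with the norm $\|f\|_\lambda^2=\|f\|_{H^1}^2+\lambda^2\|\sd f\|^2$. The two terms of $\fp_\lambda$ which are linear in $\lambda$ cancel on the diagonal. By \eqref{ops}, $\fp_\lambda$ is thus bounded and coercive on $\Pi'V$, uniformly in $\ep$ and $\lambda>0$. By \eqref{T}--\eqref{e2},
\[
|\fp_\lambda(Th,f)|+|\fp_\lambda(f,Th)|\le C\lambda\|h\|\,\|f\|_\lambda,\qquad f\in\Pi'V.
\]
The Lax--Milgram lemma gives a unique $f_h\in\Pi'V$ such that $\fp_\lambda(Th+f_h,\cdot)=0$ on $\Pi'V$. It satisfies $\|f_h\|_\lambda\le C\lambda\|h\|$, and the map $h\mapsto f_h$ depends continuously on $\lambda>0$. For $h,h'\in\Pi L^2$, the same estimates give
\[
\fp_\lambda(Th+f_h,Th')=\big\la(2\ep^2E\sA E^{-1}-2c\lambda|D|^{-1}\partial_x)h,h'\big\ra
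+O(\ep^2\lambda+\lambda^2)\|h\|\|h'\|.
\]
If, for some $h\ne0$, this vanishes for all $h'$, then $\fp_\lambda(Th+f_h,\cdot)=0$ on $V$, and $\lambda$ is an eigenvalue.

Define $\sP(\mu)$ on $\Pi^\ep L^2$ by writing the left-hand side as $2\ep^2\la E\sP(\mu)E^{-1}h,h'\ra$. On the remaining frequencies put $\sP(\mu)=p_0(D)-i\mu$, which is injective. The symbol of $|D|^{-1}\partial_x$ at $\mathbf e+\ep\xi$ is $i+O(\ep^2|\xi|^2)$, and the bound on $\mathsf R(\mu)$ follows.
\end{proof}

\subsection{Splitting of the Jordan block}

Let $\mu=\sqrt{\sigma\ep}$, with $\sigma\in[\fm/\fv,5\fm/\fv]$. We construct three approximate null vectors of $\sP=\sP(\mu)$. All remainders below are measured in $L^2$.

Equation \eqref{reduced} is translation invariant. Hence
\[
\phi^*=E^{-1}\partial_x\eta_1=i\zeta+\ep\zeta_X
\]
satisfies $\sA\phi^*=0$ exactly. It is bounded in $H^2$, since $\zeta=\Pi^\ep\zeta$, and $-i\phi^*=b+O(\ep^2)$ by \eqref{zeta}. Set
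\[
\phi_0=\phi^*+\mu\alpha+\mu^2\beta_0+\mu^3\alpha_2,\qquad
\phi_1=\partial_X(Q+\ep Q_1)+\mu\beta_1,\qquad
\phi_2=\partial_Y(Q+\ep Q_1)+\mu\beta_2,
\]
and $f_j=\sP\phi_j$. By \eqref{A}--\eqref{chain}, \eqref{b}, and Lemma~\ref{l-pencil},
\begin{gather*}
f_0=\ep\mu^2(\sA_1\beta_0-i\alpha_1)-i\mu^4\alpha_2+O(\ep^{5/2}),\\
f_1=-\mu^2XQ+O(\ep^{3/2}),\qquad f_2=-\tfrac12\mu^2YQ+O(\ep^{3/2}).
\end{gather*}
By \eqref{sym} and \eqref{chain}, $\la n_0,\sA_1\beta_0\ra=-\la iQ_1,\sA_0\beta_0\ra=-\la Q_1,\alpha_0\ra$. Together with Lemma~\ref{l-vk} and \eqref{pair}, this gives
\[
\la n_0,f_0\ra=\tfrac3{16}\fm\ep\mu^2-\tfrac1{16}\fv\mu^4+O(\ep^{5/2}).
\]

By Lemma~\ref{l-inv}, there are unique $w_j\in H^2$ and $a_j\in\cK$ such that
\[
\sP w_j+a_j=f_j,\qquad \pi_{\cK}w_j=0.
\]
They are continuous in $\mu$, and $\|w_j\|_{H^2}\le C\|f_j\|$. Since $\sA$ is symmetric and $\|\sA n_l\|=O(\ep)$,
\[
\la n_l,a_j\ra=\la n_l,f_j\ra+O(\ep^{1/2}\|f_j\|).
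\]
Consider the real matrix $(\la n_l,a_j\ra)_{0\le l,j\le2}$. After dividing its first column by $\ep^2$ and the other two by $\ep$, we obtain
\[
\begin{pmatrix}
\frac{\sigma}{16}(3\fm-\sigma\fv)&0&0\\
O(1)&\frac\sigma2\|Q\|^2&0\\
O(1)&0&\frac\sigma4\|Q\|^2
\end{pmatrix}+O(\ep^{1/2}).
\]
By the intermediate value theorem, its determinant vanishes at some $\sigma=3\fm/\fv+O(\ep^{1/2})$.

For this $\sigma$ there is a nontrivial relation $\sum_jt_ja_j=0$, and then $\sP\sum_jt_j(\phi_j-w_j)=0$. The vector $\sum_jt_j(\phi_j-w_j)$ is nonzero, because $\pi_{\cK}(\phi_j-w_j)=n_j+O(\ep^{1/2})$. By Lemma~\ref{l-pencil}, $\lambda=\ep^{5/2}\sqrt\sigma/c$ is an eigenvalue of $\cJ\cL$. This proves Theorem~\ref{t2}~(1), apart from the smoothness of the eigenvector, which is part of the next lemma.

\section{Nonlinear instability}\label{s-nonlin}

In this section the wave is fixed, and constants may depend on it. We complexify $\X$ when speaking of eigenvectors.

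\begin{lemma}\label{l-group}
The operator $\cJ\cL$ generates a strongly continuous group on $\X$. It has an eigenvalue $\lambda_*$ such that $\Lambda:=\Re\lambda_*>0$ and $\|e^{t\cJ\cL}\|\le Ce^{5\Lambda t/4}$ for $t\ge0$. All eigenvectors whose eigenvalues have positive real part belong to $H^\infty\times H^\infty$.
\end{lemma}

\begin{proof}
Let $B=\cR'(\eta_1)\Pi$. In Fourier variables its kernel is supported in $\Omega\times\Omega$ and is bounded by a square integrable function of $k-k'$, so $B$ is compact. By \eqref{T},
\[
\la(A-B)h,h\ra=\la g_c(D)\Pi h,\Pi h\ra+\la A(h-T\Pi h),h-T\Pi h\ra.
\]
Since $g_c$ is bounded below on $\Omega$ and $h-T\Pi h\in\Pi'H^1$, this form is coercive on $H^1$.

Replacing $A$ by $A-B$ in \eqref{hess} therefore gives a coercive operator $\cL_+$ on $\X$. The operator $\cJ$, acting from $\X^*$ to $\X$ on its maximal domain, is a matrix Fourier multiplier with $\cJ^*=-\cJ$. Hence $\cJ\cL_+$ is skew-adjoint for the scalar product $\la\cL_+\cdot,\cdot\ra$ and generates a unitary group. The difference $\cJ\cL-\cJ\cL_+:(h,\chi)\mapsto(0,-Bh)$ is compact on $\X$.

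A compact perturbation of a generator is again a generator, with the same essential growth bound. If the growth bound of a semigroup exceeds its essential growth bound, it is the real part of an eigenvalue of the generator. For both facts see \cite[Proposition~IV.2.12 and Corollary~IV.2.11]{EN}. Here the essential growth bound is at most zero, and the growth bound is positive by Section~\ref{s-lin}. This gives $\lambda_*$.

Let $(h,\chi)$ be an eigenvector with $\Re\lambda>0$. Extend the pairings in $\fp_\lambda$ sesquilinearly, and let $\mathcal P:V\to V^*$ be the operator of the resulting form with $A$ replaced by $A-B$. Then
\[
\Re\big(\bar\lambda\,(\mathcal Pf)(f)\big)=\Re\lambda\,\big(\la(A-B)f,f\ra+|\lambda|^2\la G^{-1}f,f\ra\big),
\]
so $\mathcal P$ is invertible, and $h=-\mathcal P^{-1}Bh$. The operator $\tau_a\mathcal P\tau_{-a}$ is obtained from $\mathcal P$ by replacing $\eta$ with $\tau_a\eta$, so it depends smoothly on $a$. The function $\tau_aBh$ is smooth in $a$ as well, since its frequencies lie in $\Omega$. Hence $a\mapsto\tau_ah\in V$ is smooth. The formula $\chi=Zh+\lambda G^{-1}h$ then shows that $a\mapsto\tau_a\chi\in\dot H^{1/2}$ is smooth. Finally, $\chi\in H^{-1}$ by \eqref{eig}. Thus $h,\chi\in H^\infty$.
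\end{proof}

\begin{lemma}\label{l-quad}
For $w$ small in $\X^2$, one has $\|\cJ(H-cP)'(u_c+w)-\cJ\cL w\|_{\X}\le C\|w\|_{\X^2}^2$.
\end{lemma}

\begin{proof}
Put $f=|D|^{1/2}\psi$, so that $H=\frac12\la\cN(\eta)^{-1}f,f\ra+U(\eta)$. By Lemma~\ref{l-dn}, the nonlinear part of the vector field is a series of $n$-linear expressions in $\eta$ and $f$, with at most two factors $f$. Their symbols, including the weight in the norm of $\X$, are bounded by $C^n\la k\ra^{3/2}\prod|k^j|$, where the product is over the factors $\eta$.

We use $\la k\ra^{3/2}\le n^2\sum_j\la k^j\ra^2$ and \eqref{young}, placing one of the factors $|D|\eta$, $f$ in $H^2$ and the others in $W^0$. Since $H^2\subset W^0$, the series and its first two derivatives converge uniformly on bounded subsets of $\X^2$ on which $\|\eta\|_{W^1}$ is small. The claim follows from Taylor's formula.
\end{proof}

We now prove Theorem~\ref{t2}~(2). Let $\phi$ be an eigenvector for $\lambda_*$ with $\|\phi\|_{\X}=1$ and $\Re\phi\ne0$. For a small $\nu>0$, to be fixed below, put $T_n=n$ and
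\[
w_n(t)=\nu\Re\big(e^{\lambda_*(t-T_n)}\phi\big),\qquad u_n(0)=u_c+w_n(0).
\]
By Lemma~\ref{l-group}, $u_n(0)\to u_c$ in $H^\infty\times H^\infty$.

Suppose that $u_n$ is a solution on $[0,T_n]$ bounded by $R$ in $\X^8$, and let $w=u_n-u_c$ in the moving frame. By interpolation, $\|w\|_{\X^2}\le C_R\|w\|_{\X}^{3/4}$. As long as $\|w(t)\|_{\X}\le2\nu e^{\Lambda(t-T_n)}$, Lemmas~\ref{l-group} and~\ref{l-quad} and Duhamel's formula give
\[
\|w(t)-w_n(t)\|_{\X}\le C_R\int_0^te^{\frac54\Lambda(t-s)}\big(\nu e^{\Lambda(s-T_n)}\big)^{3/2}ds
\le C_R'\big(\nu e^{\Lambda(t-T_n)}\big)^{3/2}.
\]
If $\nu$ is small, independently of $n$, this improves the assumed bound. So the bound holds on $[0,T_n]$, and
\begin{equation}\label{final}
u_n(T_n)=u_c+\nu\Re\phi+O(\nu^{3/2})\quad\text{in }\X.
\end{equation}

The vectors $\partial_xu_c$ and $\partial_yu_c$ are linearly independent and lie in $\ker\cJ\cL$. On the other hand, $\cJ\cL$ is injective on the span of $\Re\phi$ and $\operatorname{Im}\phi$. So $\Re\phi$ has a positive distance $d$ from the span of $\partial_xu_c$ and $\partial_yu_c$. Moreover, $\|\tau_au_c-u_c\|_{\X}\ge\min(|a|,1)/C$, since $\tau_au_c\ne u_c$ for $a\ne0$ and $\tau_au_c\rightharpoonup0$ as $|a|\to\infty$.

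If $\|u_n(T_n)-\tau_au_c\|_{\X}\le\nu$, it follows that $|a|\le C\nu$ and $\tau_au_c=u_c-a\cdot\nabla u_c+O(\nu^2)$. By \eqref{final}, we then have $\|u_n(T_n)-\tau_au_c\|_{\X}\ge d\nu-C\nu^{3/2}$. For small $\nu$, this proves the claim with $\delta=\nu\min(1,d/2)$.

Finally, a solution which remains within distance one of the translates of $u_c$ in $H^{s+1}\times H^{s+1/2}$, $s\ge8$, is bounded in $\X^8$ by a constant depending only on $u_c$. Taking $R$ equal to this constant gives orbital instability. Theorem~\ref{t2} is proved.

\appendix
\section{Expansion of the Dirichlet--Neumann operator}\label{s-app}

Analyticity of $G(\eta)$ is classical; see \cite{BGW22} for a setting close to ours. We give a short proof of the version used above.

\begin{lemma}\label{l-dn}
If $\|\eta\|_{W^1}$ is small, then $G(\eta)^{-1}=\sd\,\cN(\eta)\,\sd$, where
\[
\cN(\eta)f=f+\sum_{n\ge1}\cN_n(\eta,\dots,\eta,f).
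\]
The symbol of $\cN_n$ is bounded by $C^n|k^1|\cdots|k^n|$, where $k^1,\dots,k^n$ are the frequencies of the factors $\eta$. The operator $\cN(\eta)^{-1}$ has an expansion of the same kind.
\end{lemma}

\begin{proof}
The change of variables $z\mapsto z-\eta(\bx)$ maps the fluid domain onto the lower half-space $\R^3_-$. It turns the Dirichlet integral into $\int\nabla\phi\cdot(1+\mathbb M)\nabla\phi$, where
\[
\mathbb M=\begin{pmatrix}0&-\nabla\eta\\-\nabla\eta^{T}&|\nabla\eta|^2\end{pmatrix}.
\]
Let $\mathbb P$ be the orthogonal projection of $L^2(\R^3_-,\mathbb C^3)$ onto gradients. The map $\mathbb Ef=\nabla(e^{z|D|}\sd f)$ is an isometry from $L^2(\R^2)$ into the range of $\mathbb P$, and $\mathbb E^*\nabla\phi=|D|^{1/2}\phi|_{z=0}$. The weak form of the Neumann problem $G(\eta)\psi=|D|^{1/2}f$ is $(1+\mathbb P\mathbb M)\nabla\phi=\mathbb Ef$, with $\psi=\phi|_{z=0}$. Therefore
\[
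\cN(\eta)=\sum_{j\ge0}\mathbb E^*(-\mathbb P\mathbb M)^j\mathbb E.
\]
The operators $\mathbb E$ and $\mathbb P$ commute with horizontal translations, so they are Fourier multipliers with operator-valued symbols of norm at most one. The matrix $\mathbb M$ does not depend on $z$ and is the sum of a linear and a quadratic expression in $\nabla\eta$. There are at most $2^n$ terms of degree $n$ in $\eta$, and each has symbol bounded by $C^n|k^1|\cdots|k^n|$. The Neumann series gives the statement for $\cN(\eta)^{-1}$.
\end{proof}

Since $L(\eta)=\frac12\la\cN(\eta)\sd\eta_x,\sd\eta_x\ra$, this lemma and the Taylor series of $U$ give \eqref{series}. The first terms are as follows; they also appear in \cite{BGW22}.

\begin{lemma}\label{l-L}
Let $\varphi=|D|^{-1}\eta_x$ and $r=\operatorname{div}(\eta\nabla\varphi)$. Then
\begin{gather}
L_3'(\eta)=\tfrac12(\eta_x^2-|\nabla\varphi|^2)-(\eta\eta_x)_x-|D|^{-1}r_x,\label{L3}\\
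L_4(\eta)=\frac12\la|D|^{-1}r,r\ra-\frac12\int\eta^2\,\nabla\eta_x\cdot\nabla\varphi.\label{L4}
\end{gather}
\end{lemma}

\begin{proof}
The expansion of Craig and Sulem \cite{CS}, in infinite depth, is $G=|D|+G_1+G_2+\cdots$, with
\[
G_1=-\operatorname{div}\eta\nabla-|D|\eta|D|,\qquad
G_2=|D|\eta|D|\eta|D|-\tfrac12\big(|D|\eta^2|D|^2+|D|^2\eta^2|D|\big).
\]
Inverting it, we find
\[
L_3=-\frac12\la G_1\varphi,\varphi\ra=\frac12\int\eta(\eta_x^2-|\nabla\varphi|^2),
\]
whose gradient is \eqref{L3}. Since $G_1\varphi=-r-|D|(\eta\eta_x)$,
\[
L_4=\frac12\la|D|^{-1}G_1\varphi,G_1\varphi\ra-\frac12\la G_2\varphi,\varphi\ra
=\frac12\la|D|^{-1}r,r\ra+\la r,\eta\eta_x\ra+\frac12\int\eta^2\eta_x|D|\eta_x.
\]
Integration by parts and the identity $\Delta\varphi=-|D|\eta_x$ give \eqref{L4}.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AM} B. Akers and P. A. Milewski, Dynamics of three-dimensional gravity-capillary solitary waves in deep water, SIAM J. Appl. Math. 70 (2010).

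\bibitem{AC} T. R. Akylas and Y. Cho, On the stability of lumps and wave collapse in water waves, Philos. Trans. R. Soc. A 366 (2008).

\bibitem{ABZ} T. Alazard, N. Burq, and C. Zuily, On the water-wave equations with surface tension, Duke Math. J. 158 (2011).

\bibitem{BC} N. Boussa\"id and A. Comech, Nonrelativistic asymptotics of solitary waves in the Dirac equation with Soler-type nonlinearity, SIAM J. Math. Anal. 49 (2017); arXiv:1606.07308.

\bibitem{BGSW} B. Buffoni, M. D. Groves, S.-M. Sun, and E. Wahl\'en, Existence and conditional energetic stability of three-dimensional fully localised solitary gravity-capillary water waves, J. Differential Equations 254 (2013).

\bibitem{BGW18} B. Buffoni, M. D. Groves, and E. Wahl\'en, A variational reduction and the existence of a fully localised solitary wave for the three-dimensional water-wave problem with weak surface tension, Arch. Ration. Mech. Anal. 228 (2018).

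\bibitem{BGW22} B. Buffoni, M. D. Groves, and E. Wahl\'en, Fully localised three-dimensional gravity-capillary solitary waves on water of infinite depth, J. Math. Fluid Mech. 24 (2022).

\bibitem{CGNT} S.-M. Chang, S. Gustafson, K. Nakanishi, and T.-P. Tsai, Spectra of linearized operators for NLS solitary waves, SIAM J. Math. Anal. 39 (2007/08).

\bibitem{CP} A. Comech and D. Pelinovsky, Purely nonlinear instability of standing waves with minimal energy, Comm. Pure Appl. Math. 56 (2003).

\bibitem{CS} W. Craig and C. Sulem, Numerical simulation of gravity waves, J. Comput. Phys. 108 (1993).

\bibitem{DCDA} J. Diorio, Y. Cho, J. H. Duncan, and T. R. Akylas, Gravity-capillary lumps generated by a moving pressure source, Phys. Rev. Lett. 103 (2009).

\bibitem{Dy} K. B. Dysthe, Note on a modification to the nonlinear Schr\"odinger equation for application to deep water waves, Proc. R. Soc. Lond. A 369 (1979).

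\bibitem{EN} K.-J. Engel and R. Nagel, One-Parameter Semigroups for Linear Evolution Equations, Springer, 2000.

\bibitem{FSV} S. Friedlander, W. Strauss, and M. Vishik, Nonlinear instability in an ideal fluid, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 14 (1997).

\bibitem{GSS} M. Grillakis, J. Shatah, and W. Strauss, Stability theory of solitary waves in the presence of symmetry, I, J. Funct. Anal. 74 (1987).

\bibitem{GS} M. D. Groves and S.-M. Sun, Fully localised solitary-wave solutions of the three-dimensional gravity-capillary water-wave problem, Arch. Ration. Mech. Anal. 188 (2008).

\bibitem{Ho} S. J. Hogan, The fourth-order evolution equation for deep-water gravity-capillary waves, Proc. R. Soc. Lond. A 402 (1985).

\bibitem{KA} B. Kim and T. R. Akylas, On gravity-capillary lumps, J. Fluid Mech. 540 (2005).

\bibitem{Kw} M. K. Kwong, Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$, Arch. Rational Mech. Anal. 105 (1989).

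\bibitem{PVC} E. I. P\u{a}r\u{a}u, J.-M. Vanden-Broeck, and M. J. Cooker, Nonlinear three-dimensional gravity-capillary solitary waves, J. Fluid Mech. 536 (2005).

\bibitem{RT} F. Rousset and N. Tzvetkov, Transverse instability of the line solitary water-waves, Invent. Math. 184 (2011).

\bibitem{VK} N. G. Vakhitov and A. A. Kolokolov, Stationary solutions of the wave equation in a medium with nonlinearity saturation, Radiophys. Quantum Electron. 16 (1973).

\bibitem{WM} Z. Wang and P. A. Milewski, Dynamics of gravity-capillary solitary waves in deep water, J. Fluid Mech. 708 (2012).

\bibitem{W83} M. I. Weinstein, Nonlinear Schr\"odinger equations and sharp interpolation estimates, Comm. Math. Phys. 87 (1983).

\bibitem{W85} M. I. Weinstein, Modulational stability of ground states of nonlinear Schr\"odinger equations, SIAM J. Math. Anal. 16 (1985).

\bibitem{Za} V. E. Zakharov, Stability of periodic waves of finite amplitude on the surface of a deep fluid, J. Appl. Mech. Tech. Phys. 9 (1968).

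\end{thebibliography}
\end{document}
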